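\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\title[Zimmer's conjecture for homeomorphisms of surfaces]{Zimmer's conjecture for homeomorphisms of surfaces in large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theo*}{Theorem}
\newtheorem*{coro*}{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corollary}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\begin{abstract}
For $n\geq 19$, we show that every action by homeomorphisms of a finite index subgroup of $\SL_n(\Z)$ on a connected surface of finite genus factors through a finite group. This is Zimmer's conjecture for surfaces, in large rank, with no assumption of regularity, invariant measure or compactness. The same holds for arithmetic groups of $\Q$-rank at least $19$. The proof applies Nielsen theory to the infinite type surfaces obtained by removing closed invariant sets, and uses Gromov's overlap theorem to produce fixed points.
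\end{abstract}

\maketitle

\section{Introduction}

\subsection{Groups acting on the plane and big mapping class groups}

Orderability tells us which countable groups act on the line and on the circle. To find obstructions in dimension two, Calegari proposed to remove an invariant set \cite{Cal04,Cal09}. A group of orientation preserving homeomorphisms of the plane with a bounded orbit maps to the mapping class group of the plane minus a finite set or a Cantor set. Such mapping class groups act on a circle. For a Cantor set, Bavard \cite{Bav} constructed quasimorphisms from the action on the ray graph. One of her motivations was the theorem that higher rank lattices have finite image in mapping class groups of finite type \cite{FM,BF}. Bavard and Walker \cite{BW} illustrate the goal of this program with a question of Mann: is there a finitely generated torsion-free group which does not act on the plane?

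The construction has two limitations. It needs a bounded orbit, and it forgets most of what happens away from that orbit. This loss is serious, since the group of homeomorphisms of the disk fixing the boundary is not left orderable \cite{Hyd}.

\subsection{Lattices and Zimmer's conjecture}

Zimmer's conjecture predicts that, for $n\geq 4$, a finite index subgroup of $\SL_n(\Z)$ acts on compact surfaces only through finite groups. After work on analytic and area preserving actions \cite{FSh,Pol,FH}, this was proved for $C^2$ actions by Brown, Fisher and Hurtado \cite{BFH}, and for $C^1$ actions by Brown, Damjanovi\'c and Zhang \cite{BDZ}.

For homeomorphisms, the one-dimensional analogue is due to Witte \cite{Wit}, and to Deroin and Hurtado \cite{DH} for general higher rank lattices. In higher dimension there are theorems on the full group $\SL_n(\Z)$, see \cite{BV} and the survey \cite{Ye}. They rely on its finite subgroups, which disappear in finite index. The lack of obstructions for torsion-free groups, already on surfaces, is stressed in \cite{FS,KL}. We prove the following.

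\begin{theo*}[\ref{main}]
Let $n\geq 19$, let $\Gamma$ be a finite index subgroup of $\SL_n(\Z)$, and let $\Sigma$ be a connected surface of finite genus. Then every morphism $\Gamma\to\Homeo(\Sigma)$ has finite image.
\end{theo*}

The surface need not be compact or orientable, and it may have boundary. Taking $\Gamma$ torsion-free and $\Sigma=\R^2$ gives a group as in Mann's question, with no faithful action on the plane.

\begin{coro*}[\ref{arith}]
The same conclusion holds for every arithmetic subgroup of a connected almost $\Q$-simple algebraic group of $\Q$-rank at least $19$.
\end{coro*}

The genus hypothesis is needed, since every countable group is a group of deck transformations of some surface. A bound on $n$ is needed, since $\SL_3(\Z)$ acts on the sphere. We do not reach the expected bound $n\geq4$, and we do not treat cocompact lattices.

\subsection{Ideas of proofs}

The main step is to find a finite orbit for every action on the plane or the sphere. The theorem follows by applying this to the universal cover of a component of the complement of the finite orbits.

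\subsubsection{Invariant domains}
As in \cite{Cal04}, a group whose action on a domain lifts to the universal cover acts on a circle. By Witte's theorem, a lattice doing so virtually fixes the boundary of the domain. In Section \ref{s-rigid} we deduce that a lattice acting on the plane without finite orbits acts cocompactly. For a product $L$ of two such lattices, this implies that invariant partitions of closed sets into open pieces are finite. This finiteness replaces the bounded orbit.

\subsubsection{Fixed points}
In Section \ref{s-fixed} we show that elementary matrices have fixed points in the plane. Distortion is a classical tool here \cite{Pol,FH}, but we have no invariant measure. We use instead that the relations $w^iw^j=w^{i+j}$ have sublinear area in a nilpotent group centralizing $w$. Gromov's overlap theorem then gives more returns than Brouwer theory allows.

\subsubsection{Nielsen classes and triods}
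In Section \ref{s-nielsen} we remove a closed $L$-invariant set. An element $w$ commuting with $L$, and fixing another such set, has a canonical Nielsen class in the resulting surface. The subsurface on which this class makes $w$ homotopically trivial has uncountably many complementary continua. In Section \ref{s-block}, Moore's theorem on triods forces the continua of commuting elements to be nested or periodic. A maximal one is then preserved by a smaller lattice, which gives this lattice a finite orbit. The maximality argument is modelled on Witte's comparison of elementary matrices on the line \cite{Wit}.

\subsubsection{From a block to the lattice}
In Section \ref{s-up} we enlarge the subgroup with a finite orbit, one coordinate at a time. Section \ref{s-end} concludes.

\section{Rigid groups and invariant domains}\label{s-rigid}

We first record what Witte's theorem says about invariant domains of the sphere. We then prove the finiteness statement for invariant partitions.

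\subsection{Preliminaries}

\subsubsection*{Lattices}
Let $e_{ij}$ be the elementary matrices. For distinct $i,j,l$ we have $[e_{ij}^s,e_{jl}^t]=e_{il}^{st}$. We use the following facts, for $k\geq3$.
\begin{itemize}
\item[(L1)] A subgroup of $\SL_k(\Z)$ containing a nontrivial power of every $e_{ij}$ has finite index. Every finite index subgroup contains a principal congruence subgroup \cite{BMS,Tit}.
\item[(L2)] In a torsion-free finite index subgroup, every nontrivial normal subgroup has finite index \cite{Mar}.
\item[(L3)] Every action of a finite index subgroup on the circle has finite image \cite{Wit}.
\item[(L4)] A torsion-free finite index subgroup is finitely presented, of cohomological dimension $k(k-1)/2$ \cite{BS}.
\end{itemize}
Until Section \ref{s-end}, $n\geq19$ and $\Gamma$ is the principal congruence subgroup of some level $N\geq3$ in $\SL_n(\Z)$. It is torsion-free. For $I\subset\{1,\dots,n\}$ with $|I|\geq 3$, the \emph{block} $\Gamma_I$, of \emph{size} $|I|$, is the intersection of $\Gamma$ with the copy of $\SL_{|I|}(\Z)$ on the coordinates $I$. Blocks with disjoint index sets commute.

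\subsubsection*{Actions}
Until Section \ref{s-end}, all homeomorphisms preserve the orientation. The letter $X$ denotes either the sphere $\Sph^2$ or the plane $\Sph^2-\{\infty\}$. Statements about $\infty$ are to be ignored when $X$ is the sphere. We write $\Fix(H)$ for the set of points of $X$ fixed by $H$, and $\Per(H)$ for the set of points of $X$ with finite orbit. We put $\supp(g)=X-\Fix(g)$. By a theorem of Brown and Kister \cite{BK}, $g$ preserves each component of $\supp(g)$.

\subsubsection*{Domains}
A \emph{domain} is a nonempty connected open set $U\subsetneq\Sph^2$, and $\partial U$ is its boundary in $\Sph^2$. The \emph{holes} of $U$ are the components of $\Sph^2-U$. The complement of a hole is an open disk. Collapsing each hole to a point gives a sphere $\hat U=U\cup E$, where $E$ is the totally disconnected space of ends of $U$. Winding numbers identify $H_1(U;\Z)$ with the group of continuous functions $E\to\Z$ modulo constants.

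If $U$ has at least three holes, we give it a complete hyperbolic metric of the first kind. Let $\tilde U$ be its universal cover and $\pi$ the deck group. The group of lifts to $\tilde U$ of homeomorphisms of $U$ acts on the circle at infinity, extending the action of $\pi$. This goes back to Nielsen; see \cite{Cal04,CC} for infinite type. A lift acting trivially on this circle commutes with $\pi$.

\subsection{Boundaries of invariant domains}

\begin{definition}
A finitely generated group is \emph{rigid} if every action on the circle of each of its finite index subgroups has finite image.
\end{definition}

Blocks and products of disjoint blocks are rigid by (L3). A rigid group $H$ does not surject onto $\Z$. Hence its derived subgroups $H'$ and $H''$ have finite index.

\begin{lemma}\label{boundary}
Let a rigid group $H$ act on $\Sph^2$ and preserve a domain $U$. If the action on $U$ lifts to an action on its universal cover, then $H''$ fixes $\partial U$ pointwise.
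\end{lemma}

The hypothesis holds if $U$ is simply connected, or if $H$ fixes a point of $U$.

\begin{proof}
We first show that $H'$ preserves each hole. This is clear if there are at most two. Otherwise $H$ acts on the circle at infinity of $\tilde U$ through a finite group, which is cyclic. So the lifts of elements of $H'$ commute with $\pi$. Then $H'$ acts trivially on $H_1(U;\Z)$, hence on $E$.

Let $Y$ be a hole which is not a point. The group $H'$ acts on the circle of prime ends of the disk $\Sph^2-Y$, again through a finite cyclic group. So $H''$ fixes every prime end. It therefore fixes the accessible points of $\partial Y$, which are dense in $\partial Y$. Finally, each point of $\partial U$ lies in the boundary of a hole.
\end{proof}

\begin{corollary}\label{per}
Let a rigid group $H$ act on $X$ with $\Per(H)\neq\emptyset$.
\begin{enumerate}
\item Every nonempty closed invariant subset of $X$ meets $\Per(H)$.
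\item There is a finite index subgroup $H_0$ with $\Per(H)=\Fix(H_0)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $H_1$ be the stabilizer of a point $p\in\Per(H)$. Let $M\subset X$ be nonempty, closed and $H_1$-invariant, with $p\notin M$. By Lemma \ref{boundary}, $H_1''$ fixes the boundary of the component of $X-M$ containing $p$. This boundary meets $M$, which proves (1). It contains $M$ when $M$ is a finite orbit, which proves (2) with $H_0=H_1''$.
\end{proof}

\subsection{Cocompactness and invariant partitions}

\begin{lemma}\label{cocompact}
Let a finite index subgroup $H$ of a block act on $X$ without finite orbits. Then some compact set $D\subset X$ meets every nonempty closed invariant subset of $X$. In particular, for any group of homeomorphisms containing the image of $H$, every nonempty closed invariant set contains a minimal one.
\end{lemma}

\begin{proof}
We may assume that $X$ is the plane. The group $H$ acts freely and cocompactly on a simply connected $2$-complex $Z$. Since $X$ is contractible, there is an equivariant map $u:Z\to X$. Let $D$ be the image of a compact set whose translates cover $Z$.

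Suppose that a nonempty closed invariant set $M$ misses $D$. Then $u(Z)$ lies in a component $U$ of $X-M$, and $U$ is invariant. Lift $u$ to $\tilde u:Z\to\tilde U$. Each $h\in H$ has a unique lift $\tilde h$ with $\tilde h\tilde u=\tilde uh$, so the action on $U$ lifts. By Lemma \ref{boundary}, the points of $\partial U\cap X$ have finite orbits, a contradiction. The last claim follows from Zorn's lemma.
\end{proof}

From now on $L=L_1\times L_2$ is the product of two disjoint blocks, of sizes $4$ and $5$.

\begin{lemma}\label{partition}
Let $L$ act on $X$, and suppose that neither factor has a finite orbit. Let $K\subset X$ be closed and invariant. Then every invariant partition of $K$ into relatively open sets is finite.
\end{lemma}

\begin{proof}
The union of an $L_i$-orbit of pieces is closed. So it meets the compact set given by Lemma \ref{cocompact} for $L_i$. A compact set meets finitely many pieces. Hence, for $i=1,2$, there are finitely many $L_i$-orbits of pieces.

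It follows that the stabilizer $S\leq L$ of a piece projects onto finite index subgroups $S_1\leq L_1$ and $S_2\leq L_2$. The group $S\cap L_i$ is normal in $S_i$, and
$$S_1/(S\cap L_1)\simeq S_2/(S\cap L_2).$$
If these quotients were infinite, (L2) would give $S_1\simeq S_2$, contradicting (L4). So $S$ has finite index in $L$.
\end{proof}

\section{Fixed points of elementary matrices}\label{s-fixed}

This section is devoted to the following statement.

\begin{prop}\label{fixed}
Let $\Gamma$ act on $X$, and let $t$ be a positive multiple of $N$. Then every $w=e_{ij}^t$ has a fixed point in $X$.
\end{prop}

On the sphere this is Lefschetz's theorem. On the plane we need two results.

\begin{theo*}[Brouwer, see \cite{Fra}]
Let $w$ be an orientation preserving homeomorphism of the plane without fixed points. If $\Delta$ is an open disk with $w\Delta\cap\Delta=\emptyset$, then $w^k\Delta\cap\Delta=\emptyset$ for all $k\neq0$.
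\end{theo*}

\begin{theo*}[Gromov \cite{Gro}, see also \cite{DKW}]
There is $c>0$ with the following property, for all large $m$. For every continuous map from the $2$-skeleton of the simplex with $m$ vertices to $\R^2$, some point lies in the images of at least $cm^3$ triangles.
\end{theo*}

\subsection{A nilpotent group centralizing $w$}

We use a jet group. The small fillings of these groups are due to Young \cite{You}; we construct by hand the ones we need.

Let $\mathcal P$ be the space of real polynomials of degree at most $2$ in two variables, and $\mathcal P_\Z$ the lattice of those with integer coefficients. The group $\Lambda=(t\Z)^2\ltimes t\mathcal P_\Z$ acts freely, properly and cocompactly on $\mathcal J=\R^2\times\mathcal P$ by
$$(a,q)\cdot(x,p)=\big(x+a,\ p(\cdot-a)+q\big).$$
Its affine action on $\mathcal P\simeq\R^6$ embeds it in the congruence subgroup of level $t$ of $\SL_7(\Z)$. The constant polynomial $t$ is central, and becomes the $t$-th power of an elementary matrix. After permuting coordinates, we may thus assume that $\Lambda\leq\Gamma$ and that this element is $w$.

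\begin{lemma}\label{filling}
There is a compact set $\mathcal J_0\subset\mathcal J$ with the following property. For every $m$, with $R=\lceil m^{1/3}\rceil$, there is a continuous map to $\mathcal J$ from the $2$-skeleton of the simplex on $\{0,\dots,m-1\}$ such that the images $T_{ijk}$ of the triangles $i<j<k$ satisfy:
\begin{enumerate}
\item $T_{ijk}=w^i\,T_{0,j-i,k-i}$;
\item $T_{ijk}$ is covered by $7R^2$ translates of $\mathcal J_0$ under $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The \emph{graph} of a smooth function $f$ on $Q=[0,R]^2$ is the disk formed by the points $(x,T_xf)\in\mathcal J$, where $T_xf$ is the Taylor polynomial of degree $2$ at $x$. Suppose that the third derivatives of $f$ are bounded by a given constant. By Taylor's formula and cocompactness, the part of the graph over each unit square lies in a translate of a compact set depending only on that constant.

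Fix a smooth $\varphi:[0,1]\to[0,1]$, equal to $0$ near $0$ and to $1$ near $1$. Put $\varphi_s(x)=\varphi(x_s/R)$ for $s=1,2$. For $i<j<k$, let
\begin{gather*}
f_{ij}=t\big(i+(j-i)\varphi_1\big),\qquad h=t\big(j+(k-j)\varphi_1\varphi_2\big),\\
g=t\big(i+(j-i)\varphi_1+(k-j)\varphi_1\varphi_2\big).
\end{gather*}
Since $m\leq R^3$, their third derivatives are bounded independently of $m$. This determines $\mathcal J_0$.

Let $S_i$ be the graph of the constant $ti$. Send the vertex $i$ to $(0,ti)\in S_i$. The edge $\gamma_{ij}$ follows the graph of $f_{ij}$ over the bottom side of $Q$, and comes back over the same side in $S_j$.

We claim that $\gamma_{ij}\gamma_{jk}\gamma_{ik}^{-1}$ is null-homotopic in the union of $S_i,S_j,S_k$ and the graphs of $g,h,f_{ik},f_{jk}$. As the $S_l$ are disks, we may ignore the portions of paths which lie in them. The bottom side of the graph of $g$ is then $\gamma_{ij}$, and its left side is in $S_i$. Its top side is the top side of the graph of $f_{ik}$, which is homotopic to $\gamma_{ik}$ across that graph. Its right side is the right side of the graph of $h$. The left and bottom sides of the latter lie in $S_j$, so its right side is homotopic to its top side. This is the top side of the graph of $f_{jk}$, which is homotopic to $\gamma_{jk}$. The claim follows.

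Choose such a null-homotopy when $i=0$, and translate it by $w^i$ in general.
\end{proof}

\subsection{Proof of Proposition \ref{fixed}}

Suppose that $w$ has no fixed point in the plane. Since the plane is contractible, there is a continuous $\Lambda$-equivariant map $u:\mathcal J\to\R^2$. Cover $D=u(\mathcal J_0)$ by $\nu$ open disks, each disjoint from its image under $w$. By Brouwer's theorem, an orbit of $w$ visits $D$ at most $\nu$ times. As $w$ is central in $\Lambda$, the same bound holds for every $\lambda D$ with $\lambda\in\Lambda$.

Let $y\in\R^2$, and fix the differences $j-i$ and $k-i$. If $y\in u(T_{ijk})$, then $w^{-i}y$ lies in $u(T_{0,j-i,k-i})$. By Lemma \ref{filling}, this happens for at most $7\nu R^2$ values of $i$. So $y$ lies in at most $7\nu R^2m^2=O(m^{8/3})$ of the sets $u(T_{ijk})$. For large $m$, this contradicts Gromov's theorem. \qed

\section{Nielsen classes in the complement of an invariant set}\label{s-nielsen}

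In this section and the next, $\Gamma$ acts on $X$ and we assume, for a contradiction:
\begin{equation}\label{hyp}\tag{H}
\text{no block of size at least $4$ has a finite orbit in $X$.}
\end{equation}
We call a subgroup \emph{large} if it has finite index in such a block. We attach to certain subgroups commuting with $L$ a partition of the ends of an invariant domain. We then use it to find common fixed points.

\subsection{The invariant domain}

Let $M\subset X$ be a nonempty closed $L$-invariant set. Assume that some nonempty closed $L$-invariant set is disjoint from $M$.

\begin{lemma}\label{domain}
One component $U$ of $X-M$ contains all the closed $L$-invariant subsets of $X$ disjoint from $M$. It is preserved by $L$, and by every element which commutes with $L$ and preserves $M$. A large subgroup preserving $U$ preserves no hole of $U$ other than $\{\infty\}$.
\end{lemma}

\begin{proof}
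Suppose that a large subgroup preserves a hole $Y$ of some domain. Lemma \ref{boundary}, applied to the disk $\Sph^2-Y$, shows that the points of $\partial Y$ have finite orbits. So $Y=\{\infty\}$ by \eqref{hyp}.

By Lemma \ref{partition}, a closed invariant set disjoint from $M$ meets finitely many components of $X-M$. These have finite $L$-orbits. If two distinct components $U,U'$ had finite $L$-orbits, a large subgroup would preserve the hole of $U$ containing $U'$. So exactly one component has a finite $L$-orbit, and the lemma follows.
\end{proof}

In particular, if $X$ is the plane then $\{\infty\}$ is a hole of $U$. Let $\hat U=U\cup E$ be the end compactification, and $\hat X=\hat U-\{\infty\}$. The quotient map $X\to\hat X$ is proper. By \eqref{hyp} and Lemma \ref{domain}, a large subgroup preserving $U$ has no finite orbit in $\hat X$. So Lemmas \ref{cocompact} and \ref{partition} apply to the action of $L$ on $\hat X$. The nonempty set $E\cap\hat X$ is infinite, and we fix a hyperbolic metric of the first kind on $U$.

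\subsection{Fixed subsurfaces}

Let $W\leq\Gamma$ be a finitely generated subgroup which commutes with $L$ and preserves $M$.

\begin{definition}
An \emph{anchor} of $W$ is a nonempty closed $L$-invariant subset of $X$ contained in $U\cap\Fix(W)$. A \emph{lift} $\tilde W$ is an action of $W$ on $\tilde U$ covering its action on $U$. For $p\in U\cap\Fix(W)$, the lifts fixing a preimage of $p$ form one $\pi$-conjugacy class $\nu(p)$, the \emph{Nielsen class} of $p$.
\end{definition}

Since $W$ is finitely generated, $\nu$ is locally constant. An element $h$ which commutes with $W$ and preserves $U$ acts on Nielsen classes, with $\nu(hp)=h\nu(p)$. It fixes the class of $\tilde W$ if and only if it has a lift commuting with $\tilde W$. We write $\pi(\tilde W)$ for the centralizer of $\tilde W$ in $\pi$.

\begin{lemma}\label{nonabelian}
Let $p$ belong to an anchor, and $\tilde W\in\nu(p)$. Then $\nu(p)$ has a finite $L$-orbit, and $\pi(\tilde W)$ is not abelian.
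\end{lemma}

\begin{proof}
The first claim is Lemma \ref{partition}. So a large subgroup $H\leq L_1$ fixes $\nu(p)$. The lifts of its elements which commute with $\tilde W$ form an extension $\tilde H$ of $H$ by the free group $\pi(\tilde W)$. This extension cannot split over a finite index subgroup: Lemma \ref{boundary} would then give finite orbits in $E\cap\hat X$. In particular $\pi(\tilde W)$ is not trivial.

Suppose that $\pi(\tilde W)=\langle\gamma\rangle$. Passing to index two, we may assume that $\tilde H$ centralizes $\gamma$. It then preserves a component $J$ of the complement of the fixed points of $\gamma$ in the circle at infinity. So $H$ acts on the circle $J/\langle\gamma\rangle$, with a kernel of finite index. Each element of this kernel has a unique lift in $\tilde H$ fixing $J$ pointwise. These lifts give a splitting, a contradiction.
\end{proof}

When $\pi(\tilde W)$ is not abelian, let $\mathcal H(\tilde W)\subset\tilde U$ be the interior of the convex hull of its limit set. The next lemma is classical in finite type, where it is part of Nielsen's theory.

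\begin{lemma}\label{hulls}
Let $\tilde W$ and $\tilde W'$ be lifts with non-abelian centralizers. If $\mathcal H(\tilde W)$ meets $\mathcal H(\tilde W')$, then $\tilde W=\tilde W'$.
\end{lemma}

\begin{proof}
The two limit sets are perfect, and neither lies in the closure of a single gap of the other. So they contain linked pairs of points. Pairs of endpoints of axes are dense among pairs of limit points. Hence some axis $\ell$ of $\pi(\tilde W)$ is crossed by two distinct axes of $\pi(\tilde W')$. Let $\ell'$ be either of them. Let $J$ be an open arc, bounded by the endpoints of $\ell$, which meets the limit set of $\pi(\tilde W)$.

Let $w\in W$ have lifts $\tilde w$ in $\tilde W$ and $\delta\tilde w$ in $\tilde W'$, with $\delta\in\pi$. At infinity, $\tilde w$ fixes the limit set of $\pi(\tilde W)$ pointwise, and $\delta\tilde w$ fixes the endpoints of $\ell'$. So $\tilde w$ permutes the pairs of endpoints of the $\pi$-translates of $\ell'$ which cross $\ell$. These translates are finite in number modulo the stabilizer of $\ell$, so their endpoints form a closed discrete subset of $J$. Since $\tilde w$ is increasing on $J$ and has a fixed point there, it fixes this subset pointwise. Thus $\delta$ fixes an endpoint of $\ell'$. This holds for two distinct axes, so $\delta=1$.
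\end{proof}

Let $\tilde W$ be as in Lemma \ref{nonabelian}, and let $O\subset U$ be the projection of $\mathcal H(\tilde W)$. Lemma \ref{hulls}, applied to the conjugates of $\tilde W$, shows that $O=\mathcal H(\tilde W)/\pi(\tilde W)$. So $O$ is a domain whose fundamental group is the subgroup $\pi(\tilde W)$ of $\pi$.

\begin{definition}
The \emph{cells} of the Nielsen class are the components of $\hat U-O$. Their intersections with $E$ are its \emph{traces}.
\end{definition}

Cells are pairwise disjoint continua, and they depend on the metric. There are at least three of them, because $\pi_1(O)$ is not abelian. Each meets $E$, because $\pi_1(O)$ injects in $\pi$.

\begin{lemma}\label{traces}
The group $W$ preserves each trace. An element which commutes with $W$, and preserves $U$ and the Nielsen class, permutes the traces. A large subgroup made of such elements preserves no trace other than $\{\infty\}$.
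\end{lemma}

\begin{proof}
Distinct cells are separated by Jordan curves in $O$. So two ends lie in the same trace if and only if the winding number function of each element of $\pi(\tilde W)$ takes the same value on them. This proves the second claim, since a lift commuting with $\tilde W$ normalizes $\pi(\tilde W)$. If $f$ is such a function and $w\in W$, then $f\circ w-f$ is constant. The constant is zero, as $f$ and $f\circ w$ have the same maximum. This proves the first claim.

Let a large subgroup $H$ as in the statement preserve the trace $C$ of a cell $Y$. Put $V=\hat U-C$, and lift the inclusion $U\subset V$ to a map $\iota:\tilde U\to\tilde V$ between universal covers. Each lift $\tilde h$ to $\tilde U$ of an element of $H$ determines a lift $\hat h$ to $\tilde V$, by $\hat h\iota=\iota\tilde h$. This defines a morphism on the group of lifts which commute with $\tilde W$. It is trivial on $\pi(\tilde W)$, because $O$ lies in the disk $\hat U-Y\subset V$. So the action of $H$ on $V$ lifts to $\tilde V$. By Lemma \ref{boundary}, all points of $C=\partial V$ have finite orbits. Hence $C=\{\infty\}$.
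\end{proof}

\begin{lemma}\label{unique}
All points of all anchors of $W$ have the same Nielsen class. If $K\subset E\cap\hat X$ is a minimal closed $L$-invariant subset of $\hat X$, then every trace of this class is nowhere dense in $K$.
\end{lemma}

\begin{proof}
Suppose that there are two classes, with subsurfaces $O$ and $O'$. These are disjoint by Lemma \ref{hulls}. Let $Y$ be the cell of $O$ containing $O'$. The disk $\hat U-Y$ lies in one cell of $O'$, so the other cells of $O'$ lie in $Y$. Therefore $Y\cap E$ is the only trace of $O$ which meets two traces of $O'$. It has at least two points, and it is preserved by a large subgroup of $L_1$ fixing both classes. This contradicts Lemma \ref{traces}.

In particular $L$ fixes the class and permutes its traces. Suppose that a trace has nonempty interior in $K$. By minimality, the traces partition $K$ into relatively open sets. This partition is finite by Lemma \ref{partition}, which again contradicts Lemma \ref{traces}.
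\end{proof}

Thus a group $W$ with an anchor has a well defined subsurface $O_W$. We denote the cell and the trace of an end $e$ by $Y_W(e)$ and $C_W(e)$. The Nielsen class is fixed by every element which commutes with $L$ and $W$ and preserves $M$, since such an element sends anchors to anchors. If $W\leq W'$ are two such groups and $W'$ has an anchor, then $O_{W'}\subset O_W$.

\subsection{Common fixed points}

Recall that two fixed points of a surface homeomorphism $f$ have the same Nielsen class if and only if they are joined by a path $\alpha$ homotopic to $f\alpha$, with fixed endpoints. The following is a variant of the known results on fixed points linked with periodic orbits.

\begin{lemma}\label{two}
Let $f$ be an orientation preserving homeomorphism of $\Sph^2$. Let $C$ be a nonempty compact invariant set, containing no fixed point, with connected complement. Then the fixed points of $f$ form at least two Nielsen classes in $\Sph^2-C$.
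\end{lemma}

\begin{proof}
Suppose that there is only one class. Since the fixed set is compact, there is a compact set $Z\subset\Sph^2-C$ in which any two fixed points are joined by a path $\alpha$ homotopic to $f\alpha$ within $Z$.

Let $x\in C$ be recurrent, and let $\Delta$ be an open disk around $x$, disjoint from $Z$ and from $f\Delta$. Let $k\geq2$ be the first return time of $x$ to $\Delta$. Choose $\psi$ supported in $\Delta$ with $\psi(f^kx)=x$. Then $g=\psi f$ has the periodic orbit $P=\{x,\dots,f^{k-1}x\}$. It has the same fixed points as $f$, and $g\alpha=f\alpha$ for the paths above.

Remove very small disks around $P$, and compose $g$ with the radial retraction of $\Sph^2-P$ onto the resulting compact surface. This creates no fixed point. We get a self-map with a single fixed point class, whose index is the Lefschetz number $2$ of $g$. If $k\geq3$, this contradicts Jiang's theorem \cite{Jia}: on a compact connected surface of negative Euler characteristic, every fixed point class of a self-map has index at most $1$. If $k=2$, it is a map of degree $-1$ of an annulus, and such a map has two essential classes.
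\end{proof}

\begin{prop}\label{common}
Assume \eqref{hyp}. Let $w,w'\in\Gamma$ commute with each other and with $L$. If each has a fixed point in $X$, then they have a common one.
\end{prop}

\begin{proof}
Suppose not. We use the above constructions with $M=\Fix(w')$ and $W=\langle w\rangle$. The set $\Fix(w)$ is an anchor, so it lies in a single Nielsen class of $U$. Let $\tilde w$ be a corresponding lift.

By the theorem of Cartwright and Littlewood \cite{CL}, an orientation preserving homeomorphism of the plane which preserves a non-separating continuum fixes a point of it. Apply this in the complement of a point of $\Fix(w)$. Since $\Fix(w)\subset U$, we find that $w$ fixes no end other than $\infty$.

By Lemma \ref{traces}, the trace of $\infty$ is $\{\infty\}$. Let $C$ be any other trace, and $V=\hat U-C$. The set $C$ is compact and $w$-invariant, and contains no fixed point. The points of $\Fix(w)$ have the same Nielsen class in $V$. It is the class of the lift $\hat w$ defined by $\hat w\iota=\iota\tilde w$, with $\iota$ as in the proof of Lemma \ref{traces}.

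If $X$ is the plane, we claim that $\infty$ is also in this class. Choose a Jordan curve $c\subset O_W$ separating $C$ from $\infty$. It bounds a disk in $V$ containing $\infty$. Let $\tilde c$ be a lift of $c$ to $\mathcal H(\tilde W)$, invariant under the corresponding $\gamma\in\pi(\tilde W)$. Since $\tilde w$ commutes with $\gamma$, the paths $\tilde c$ and $\tilde w\tilde c$ are $\gamma$-equivariantly homotopic. So the Jordan curves $\iota\tilde c$ and $\hat w\iota\tilde c$ of the plane $\tilde V$ are homotopic in the complement of the preimages of $\infty$. The first surrounds exactly one such preimage $\tilde\infty$, and the second surrounds only $\hat w\tilde\infty$. Hence $\hat w\tilde\infty=\tilde\infty$.

All fixed points of $w$ in $\hat U$ are thus in one Nielsen class of $V$. This contradicts Lemma \ref{two}.
\end{proof}

\section{A block with a finite orbit}\label{s-block}

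We now compare the cells of commuting elementary matrices, and contradict \eqref{hyp}.

\subsection{Triods}

A \emph{triod} is a union $Y\cup Y_0\cup Y_1\cup Y_2$ of continua, where the $Y_j$ are pairwise disjoint and each of them meets $Y$ without being contained in $Y$.

\begin{lemma}[Moore \cite{Moo}]\label{triod}
A family of pairwise disjoint triods in the sphere is countable.
\end{lemma}

\begin{proof}
For each triod choose, in a fixed countable family, three disjoint closed disks $\Delta_j$ such that the interior of $\Delta_j$ meets $Y_j$, and $\Delta_j$ misses $Y$ and the two other continua. In an uncountable family, three triods have the same disks. Remove the interiors of the disks. In each of these triods, the component containing $Y$ of what remains meets the three boundary circles. Disjoint connected neighborhoods of these three components, together with the disks, give a planar graph with a $K_{3,3}$ minor. This is impossible.
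\end{proof}

\subsection{Comparison of cells}

\begin{prop}\label{block}
For every action of $\Gamma$ on $X$, some block of size at least $4$ has a finite orbit in $X$.
\end{prop}

\begin{proof}
Assume \eqref{hyp}. Since $n\geq 4+5+6+4$, we can choose a block $\Gamma_J$ of size $6$ and a block $B$ of size $4$, disjoint from each other and from the factors of $L$. Let $z\in B$ be the $N$-th power of an elementary matrix, and $M=\Fix(z)$. This set is nonempty by Proposition \ref{fixed}.

Let $\mathcal R$ be the set of the $e_{ij}^N$ with $i\neq j$ in $J$. Call two of its elements \emph{disjoint} if their four indices are distinct.

\emph{Anchors.} Let $w,w'\in\mathcal R$ be disjoint, and $W=\langle w,w'\rangle$. By Propositions \ref{fixed} and \ref{common}, $\Fix(W)$ is nonempty. So it contains minimal closed $L$-invariant sets, by Lemma \ref{cocompact}. The union of these is $B$-invariant. If it lay in $M$, the action of $B$ on it would have $z$ in its kernel. By (L2), $B$ would have a finite orbit. So one of these minimal sets is not contained in $M$, and is therefore disjoint from $M$.

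Hence Section \ref{s-nielsen} applies to $M$. The group $\Gamma_J$ preserves the domain $U$, and all the groups $\langle w\rangle$ and $\langle w,w'\rangle$ have anchors.

\emph{Choice of an end.} Let $K\subset E\cap\hat X$ be a minimal closed $L$-invariant subset of $\hat X$. For each disjoint pair, only countably many cells of $\langle w,w'\rangle$ contain a triod, by Lemma \ref{triod}. Their traces are nowhere dense in $K$, by Lemma \ref{unique}. By Baire's theorem there is $e\in K$ such that, for every disjoint pair, the cell $Y_{\langle w,w'\rangle}(e)$ contains no triod.

\emph{Comparison.} Let $w,w'$ be disjoint. The element $w'$ permutes the traces of $w$. We claim that if the $w'$-orbit of $C_w(e)$ is infinite, then
\begin{equation}\label{nested}
C_w(e)\subsetneq C_{w'}(e).
\end{equation}
Indeed, the cells $Y_w({w'}^je)$, for $j=0,1,2$, are then pairwise disjoint. Each meets $Y_{w'}(e)$, at the point ${w'}^je$. The union of these four continua is connected, and misses $O_{\langle w,w'\rangle}\subset O_w\cap O_{w'}$. So it lies in $Y_{\langle w,w'\rangle}(e)$, and is not a triod. Hence ${w'}^jC_w(e)\subset C_{w'}(e)$ for some $j$. Since $C_{w'}(e)$ is $w'$-invariant, it contains both $C_w(e)$ and $w'C_w(e)$. This proves \eqref{nested}.

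\emph{Conclusion.} Choose $w=e_{ij}^N\in\mathcal R$ with $C_w(e)$ maximal for inclusion. By \eqref{nested}, every $w'\in\mathcal R$ disjoint from $w$ has a nontrivial power preserving $C_w(e)$. By (L1), these powers generate a finite index subgroup of the block $\Gamma_{J-\{i,j\}}$, which has size $4$. This large subgroup commutes with $w$, fixes its Nielsen class, and preserves a trace containing $e\neq\infty$. This contradicts Lemma \ref{traces}.
\end{proof}

\section{From a block to the whole lattice}\label{s-up}

We drop \eqref{hyp}. Let $\Gamma$ act on $X$, and let $H=\Gamma_I$ be a block of size at least $4$ with a finite orbit. Let $m\notin I$. We show that $G=\Gamma_{I\cup\{m\}}$ has a finite orbit.

Let $A^+$ and $A^-$ be the free abelian groups generated by the $e_{im}^N$, and by the $e_{mi}^N$, for $i\in I$. They are normalized by $H$, and we put $P^\pm=A^\pm\rtimes H$. By the commutator relations, a subgroup of $P^\pm$ containing a finite index subgroup of $H$ and a nontrivial power of one of these generators has finite index. With (L3), this shows that $P^\pm$ is rigid. It also gives $\Per(P^\pm)=\Per(A^\pm)\cap\Per(H)$.

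\begin{lemma}\label{radical}
Let $A$ be $A^+$ or $A^-$, and let $p\in\Per(H)-\Per(A)$. Let $t$ be a positive multiple of $N$, and let $a_j$, for $j\in I$, be the $t$-th powers of the elementary matrices defining $A$. Then for some $i$, the component $U$ of $\supp(a_i)$ containing $p$ has the following properties:
\begin{enumerate}
\item every $a_j$ preserves $U$;
\item $\partial U\cap X$ is nonempty, and is fixed pointwise by an $H$-invariant finite index subgroup $A_1$ of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
No $a_j$ fixes $p$, since $p\notin\Per(A)$. Let $U_j$ be the component of $\supp(a_j)$ containing $p$, and choose $U=U_i$ maximal for inclusion. Each $a_j$ permutes the components of $\supp(a_i)$. If $a_jU\neq U$, then $U\subset U_j$. The inclusion is strict, since $a_j$ preserves $U_j$. This proves (1).

By Proposition \ref{fixed}, $U\neq X$. The stabilizer of $p$ in the block $\Gamma_{I-\{i\}}$ commutes with $a_i$, so it preserves $U$. By Lemma \ref{boundary}, a finite index subgroup $R$ of it fixes $\partial U$ pointwise. The group generated by $R$ and the $a_j$ acts on $\partial U$. The kernel contains $a_i$ and the commutators $[r,a_j]$ for $r\in R$. So it contains a nontrivial power of every $a_l$, hence the subgroup $A_1$ of $s$-th powers in $A$, for some $s\geq1$.
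\end{proof}

\begin{prop}\label{up}
The group $G$ has a finite orbit in $X$.
\end{prop}

\begin{proof}
First, $\Per(P^\pm)$ is nonempty. This is clear if $\Per(H)$ meets $\Per(A^\pm)$. Otherwise Lemma \ref{radical} gives a nonempty closed $H$-invariant set $\Fix(A_1)$, which meets $\Per(H)$ by Corollary \ref{per}, a contradiction.

By Corollary \ref{per}, $F=\Per(P^-)$ equals $\Fix(P_0)$ for a finite index subgroup $P_0\leq P^-$. Let $p\in\Per(P^+)$, and let $H_p$ be its stabilizer in $H$. If $p\in F$, we conclude by (L1). So assume that $p\notin F$, and let $V$ be the component of $X-F$ containing $p$. It is $H_p$-invariant.

Choose $t$ such that all $a_j=e_{mj}^t$ lie in $P_0$. Let $i$, $U$ and $A_1$ be given by Lemma \ref{radical} for $A^-$. Let $V_1$ be the component of $X-\Fix(A_1)$ containing $p$. Then $V_1\subset U\subset V$. Since $H_p$ preserves $V_1$, Lemma \ref{boundary} gives
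$$\partial V_1\cap X\subset\Per(H)\cap\Per(A^-)=F.$$
Hence $V\subset V_1$, and so $U=V$.

Let $j\in I-\{i\}$. Choose $r\geq1$ such that $u=e_{jm}^r$ lies in $\Gamma$ and fixes $p$, and such that $e_{ji}^{rt}\in P_0$. Then
$$u^{\pm1}a_iu^{\mp1}=e_{ji}^{\pm rt}a_i\in P_0 .$$
The set $u^{\pm1}V=u^{\pm1}U$ is the component containing $p$ of the support of this element, so it misses $F$. Thus $u^{\pm1}V\subset V$, and $u$ preserves $V$.

So $V$ is preserved by $H_p$, by the $a_l$ and by $u$. By the commutator relations and (L1), these generate a finite index subgroup of $G$. Its action on the nonempty set $\partial V\cap X$ has $a_i$ in its kernel, hence has finite image by (L2).
\end{proof}

Propositions \ref{block} and \ref{up}, and induction on the size of the block, give:

\begin{theo}\label{orbit}
Every orientation preserving action of $\Gamma$ on the plane or on the sphere has a finite orbit. \qed
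\end{theo}

\section{Actions on surfaces}\label{s-end}

In this section $\Gamma$ is any finite index subgroup of $\SL_n(\Z)$, with $n\geq19$. We freely pass to finite index subgroups. By (L1), Theorem \ref{orbit} holds for all of them.

\begin{lemma}\label{lift}
Let $\Gamma$ act on a connected orientable surface $S$ without boundary, inducing inner automorphisms of $\pi_1(S)$. Then the action of a finite index subgroup lifts to the universal cover.
\end{lemma}

\begin{proof}
The lifts which commute with the deck group form a central extension of $\Gamma$ by the center of $\pi_1(S)$. This center is $\Z^r$ with $r\leq2$. By Borel's theorem \cite{Bor}, $H^2(\Gamma;\Q)=0$. So the class of the extension is the Bockstein of a morphism $\Gamma\to(\Q/\Z)^r$. The extension splits over its kernel, which has finite index.
\end{proof}

\begin{prop}\label{plane}
Every action of $\Gamma$ on the plane has finite image.
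\end{prop}

\begin{proof}
By Theorem \ref{orbit} and Corollary \ref{per}, we may assume that $\Gamma$ preserves the orientation and that $F=\Per(\Gamma)=\Fix(\Gamma)$ is nonempty. Suppose that $\R^2-F$ has a component $U$. If $gU\neq U$ for some $g\in\Gamma$, then $U$ is a component of $\supp(g)$, which contradicts \cite{BK}. So $\Gamma$ preserves $U$. It fixes $\partial U$ pointwise, hence fixes every end of $U$.

We claim that every $g\in\Gamma$ induces an inner automorphism of $\pi_1(U)$. This is clear if $U$ has at most two ends, so assume that it has at least three. For a finite set $E'\subset E$ with $|E'|\geq3$, the pure mapping class group of $\hat U-E'$ is an iterated extension of free groups. Since $\Gamma$ does not surject onto $\Z$, it maps trivially to this group.

Choose a base point, and a path to its image, so that $g$ induces an automorphism $g_*$ of $\pi_1(U)$. Let $\mathcal A\subset\pi_1(U)$ be a finite set containing two elements which do not commute. Choose a compact connected subsurface $S\subset U$ carrying $\mathcal A$ and $g_*\mathcal A$, whose complement in $\hat U$ consists of at least three disks, each meeting $E$. Let $E'$ contain one end in each disk. Then $S\subset\hat U-E'$ is a homotopy equivalence which factors through $U$. So $g_*$ agrees on $\mathcal A$ with conjugation by an element of $\pi_1(U)$. This element is unique, so it does not change when $\mathcal A$ is enlarged. The claim follows.

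By Lemma \ref{lift}, a finite index subgroup acts on the plane $\tilde U$. It has a finite orbit by Theorem \ref{orbit}. This orbit projects to points of $U\cap\Per(\Gamma)$, a contradiction. Hence $F=\R^2$.
\end{proof}

\begin{theo}\label{main}
Let $n\geq 19$, let $\Gamma$ be a finite index subgroup of $\SL_n(\Z)$, and let $\Sigma$ be a connected surface of finite genus. Then every morphism $\Gamma\to\Homeo(\Sigma)$ has finite image.
\end{theo}

\begin{proof}
The action restricts to the interior of $\Sigma$, lifts to the orientation cover if $\Sigma$ is not orientable, and extends to the end compactification. None of these operations changes the kernel. So we may assume that $\Sigma$ is closed and oriented, and that $\Gamma$ preserves the orientation.

If $\Sigma$ is the sphere, a finite index subgroup fixes a point by Theorem \ref{orbit}. We apply Proposition \ref{plane} to the complement of this point. Otherwise $\Gamma$ has finite image in the mapping class group of $\Sigma$, by \cite{FM} (see also \cite{BF}; for the torus this follows from (L2) and (L4)). By Lemma \ref{lift}, the action of a finite index subgroup lifts to the universal cover, and Proposition \ref{plane} applies again.
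\end{proof}

\begin{corollary}\label{arith}
Let $\mathbf G$ be a connected almost $\Q$-simple algebraic group of $\Q$-rank at least $19$, and let $\Lambda\leq\mathbf G(\Q)$ be an arithmetic subgroup. Then every action of $\Lambda$ by homeomorphisms on a connected surface of finite genus has finite image.
\end{corollary}

\begin{proof}
The relative root system of $\mathbf G$ is of classical type and contains $A_{18}$. By \cite[Theorem 7.2]{BT}, there is a $\Q$-morphism $\SL_{19}\to\mathbf G$ with finite kernel. It maps a finite index subgroup of $\SL_{19}(\Z)$ into $\Lambda$. By Theorem \ref{main}, the kernel of the action of $\Lambda$ is infinite. It has finite index by Margulis' normal subgroup theorem \cite{Mar}.
\end{proof}

\end{document}
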